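\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dC}{\mathbb C}\newcommand{\dR}{\mathbb R}\newcommand{\dQ}{\mathbb Q}
\newcommand{\dK}{\mathbb K}\newcommand{\dH}{\mathbb H}\newcommand{\dV}{\mathbb V}
\newcommand{\bA}{\mathbf A}\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}
\newcommand{\fD}{\mathfrak D}\newcommand{\fT}{\mathfrak T}
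\newcommand{\sF}{\mathscr F}\newcommand{\sS}{\mathscr S}
\newcommand{\rD}{\mathrm D}\newcommand{\rE}{\mathrm E}\newcommand{\rF}{\mathrm F}
\newcommand{\rL}{\mathrm L}\newcommand{\rN}{\mathrm N}\newcommand{\rR}{\mathrm R}
\newcommand{\rd}{\mathrm d}\newcommand{\te}{\mathtt e}\newcommand{\ti}{\mathtt i}
\newcommand{\tq}{\mathtt q}\newcommand{\tS}{\mathtt S}
\newcommand{\DDc}{\mathrm D\mathrm D^{\mathtt c}}
\newcommand{\ol}{\overline}\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\St}{St}

\begin{document}

\title[An exact formula for canonical archimedean heights]
{An exact formula for canonical archimedean heights of special cycles with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the canonical archimedean height pairing of special cycles with weights, on compact orthogonal and unitary Shimura varieties of any dimension, through the central derivative of a Siegel Eisenstein series. No average is taken, and the cycles may meet.
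\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The comparison of heights with Fourier coefficients goes back to Gross and Zagier \cite{GZ86}. At the archimedean place their comparison is exact. After holomorphic projection, each Fourier coefficient accounts for one local height, and this remains true for divisors with common support once tangent vectors are chosen. The work of Brylinski \cite{Bry89} and S.~Zhang \cite{Zha97} gives the same picture for higher weights on modular curves.

In Kudla's program the analytic object is the central derivative of a Siegel Eisenstein series. For the trivial weight, its archimedean terms are known to compute star products of certain Green currents that are not harmonic \cite{Kud97,Liu11,GS19,BY21}; the work of Garcia--Sankaran includes the singular coefficients. Li--Liu \cite[Proposition~10.1]{LL21} reached \emph{canonical} heights by averaging against a cusp form. Qiu \cite{Qiu26} recognized the difference between the two heights as a pairing of two theta series, and obtained a holomorphic generating series. These last two works treat unitary groups, the trivial weight, and Schwartz functions of \emph{regular support}, a condition that separates the cycles and removes all singular coefficients. For general weights, Liu \cite[Theorem~1.2]{Liu26a} proved an averaged formula over compact Shimura curves, again under regular support. It is the archimedean input of \cite{Liu26b}.

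In this article we remove from Liu's theorem the average, the support condition, and the restriction to curves. The orthogonal and unitary cases are treated together, in the following steps.
\begin{itemize}
\item In \S\ref{ss:2}, we extend the canonical height pairing to cycles that meet, by a finite part of the heat flow.
\item In \S\ref{ss:3}, we construct the Funke--Millson forms and prove their differential equations.
\item In \S\ref{ss:4}, we isolate the archimedean part of each Fourier coefficient of the derivative of the Eisenstein series, singular or not.
\item In \S\ref{ss:5} and \S\ref{ss:6}, we prove the exact formula.
\item In \S\ref{ss:7}, we assemble the heights into a cusp form.
\item In \S\ref{ss:8}, we extend the formula to noncompact Shimura curves.
\end{itemize}

We now state the results. Let $F$ be a totally real field, and let $E$ be either $F$ (the orthogonal case) or a CM extension of $F$ (the unitary case). Put $d\coloneqq[E:F]$. Let $V$ be an anisotropic quadratic or hermitian space over $E$, of signature $(p,2/d)$ at a real place $v_0$ with $p\geq1$, and positive definite at the other real places. Anisotropy is automatic if $F\neq\dQ$. Let $X$ be the associated Shimura variety of a neat level $L$. It has dimension $p$, and we write $\deg X$ for its degree with respect to the tautological line bundle.

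Write $n\coloneqq p+1=r_1+r_2$ with $r_1,r_2\geq1$. A \emph{weight} $\lambda$ is a pair of partitions $(\mu_v,\mu'_v)$ for every real place $v$, each with at most $\min(r_1,r_2)$ parts, where $\mu'_v=0$ in the orthogonal case. For $r_1=r_2$ these are the balanced weights of \cite{Liu26a}. Denote by $\ell_v$ the sum of the $r_1$-th parts of $\mu_v$ and $\mu'_v$. For totally positive definite $T_i\in\Herm_{r_i}(F)$ and \emph{arbitrary} $\phi_i\in\sS((V^\infty)^{r_i})^L$, we have special cycles $Z_{T_i}(\phi_i)$ of codimension $r_i$ with coefficients in the local system of weight $\lambda$.

Let $\rE'_\lambda$ be the central derivative of the incoherent Eisenstein series of genus $n$ attached to $\lambda$ and $\phi_1\otimes\ol{\phi_2}$. Let $\fT(T_1,T_2)$ be the set of all $T\in\Herm_n(F)$ with diagonal blocks $T_1,T_2$. On $\dH_{r_1}\times\dH_{r_2}$, the $T$-th Fourier coefficient of $\rE'_\lambda$ splits canonically as
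\[
\kappa_TP_\lambda(T)+\sum_{v\mid\infty}\cW_{T,v}
\]
(Proposition \ref{pr:split}). Here $P_\lambda$ is an explicit polynomial, $\kappa_T$ is a constant independent of $\lambda$, and $\cW_{T,v}$ depends only on the variables at $v$ and has constant term zero at infinity. For nonsingular $T$, the function $\cW_{T,v}$ is the derivative $W'_T$ of the Whittaker function if $T$ is indefinite at $v$, and is zero otherwise.

\begin{theorem}[Theorems \ref{th:heat} and \ref{th:sturm}]\label{th:main}
Suppose that $Z_i\coloneqq Z_{T_i}(\phi_i)$ is cohomologically trivial for $i=1,2$. Then
\[
\frac{2}{\deg X}\,\langle Z_1,Z_2\rangle_X=\frac{(-1)^n}{2}\lim_{t\to\infty}\te^{-t\Box}\sum_{T\in\fT(T_1,T_2)}\cW_{T,v_0}.
\]
If moreover $\ell_{v_0}>d(r_1-1)$, then we have the absolutely convergent expansion
\[
\frac{2}{\deg X}\,\langle Z_1,Z_2\rangle_X=\frac{(-1)^n}{2}\sum_{T\in\fT(T_1,T_2)}\St(\cW_{T,v_0}).
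\]
In these formulae,
\begin{itemize}
\item $\langle\;,\;\rangle_X$ is the canonical archimedean height pairing, regularized when the cycles meet (Definition \ref{de:height}); its existence is part of the assertion;
\item $\Box$ is the Maass Laplacian in the first variable at $v_0$ (\S\ref{ss:4}), so that the limit is a holomorphic projection; and
\item $\St$ is Sturm's integral \eqref{eq:sturm} in the same variable.
\end{itemize}
\end{theorem}

Theorem \ref{th:heat} also covers cycles that are not cohomologically trivial. For a real place $v$, let $V^{(v)}$ be the space with the same finite part as $V$ that has signature $(p,2/d)$ at $v$ and is positive definite at the other real places. Let $X^{(v)}$ be its Shimura variety of level $L$.

\begin{theorem}\label{th:modular}
Suppose that $r_1=r_2$ and that $\ell_v>0$ for some $v$; for curves this just says $\lambda\neq0$. Then all the cycles $Z_{T_i}(\phi_i)$ are cohomologically trivial, and the series
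\[
\sum_{T_1,T_2\gg0}\Biggl(\sum_{v\mid\infty}\frac{4\,\langle Z_{T_1}(\phi_1),Z_{T_2}(\phi_2)\rangle_{X^{(v)}}}{\deg X^{(v)}}+\sum_{T\in\fT(T_1,T_2)}\kappa_TP_\lambda(T)\Biggr)\tq^{T_1}(\tau_1)\tq^{T_2}(\tau_2),
\]
whose inner sums are finite, is a holomorphic cusp form. It has the same Petersson products with holomorphic cusp forms as the restriction of $\rE'_\lambda$.
\end{theorem}

Liu's averaged identity is recovered in Remark \ref{re:liu}. For curves and $\lambda\neq0$, Theorem \ref{th:main} holds for isotropic $V$ as well (Proposition \ref{pr:open}). We do not treat noncompact Shimura varieties of dimension at least two.

The proof rests on the fact that the Hodge Laplacian of $X$ and the Maass Laplacian agree on Funke--Millson forms. For large time, the resulting equality of heat flows replaces the average. For small time, it identifies an intrinsic regularization on $X$ with the constant terms of the singular Fourier coefficients. Some summation method is to be expected in small weights, where Sturm's integral need not give the holomorphic projection \cite{Mau16}.

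Several ideas are borrowed. The use of lowering operators on the Eisenstein series, and the analysis of singular coefficients in the trivial weight, follow \cite{GS19}. The case of curves of Propositions \ref{pr:forms}(2) and \ref{pr:lowering} is in \cite{Liu26a}. The pairing $B$ of two theta series comes from \cite{Qiu26}, and its orthogonality to holomorphic cusp forms from \cite{LL21}. Green currents are built from heat kernels in \cite{Hei01,CTY26}. Pluriharmonic differential operators are studied in \cite{Ibu99}.

\subsubsection*{Notation}
\begin{itemize}
\item We write $\dK=\dR$ if $d=1$ and $\dK=\dC$ if $d=2$, and identify $E_v$ with $\dK$ at each real place. The symbol $\Herm_r$ denotes symmetric or hermitian matrices, and $b^*$ is the conjugate transpose of $b$.
\item We put $k\coloneqq\frac12\dim_FV=\frac{dp}{2}+1$. The group $H$ is $\mathrm{SO}(V)$ or $\mathrm U(V)$, and $G_r$ is $\mathrm{Mp}_{2r}$ or $\mathrm U(r,r)$. The Weil representation $\omega$ is taken with respect to the standard additive character and, if $d=2$, a fixed splitting character.
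\item A tuple $x\in V^r$ is a column, $T(x)\coloneqq((x_i,x_j))_{i,j}$, and $V^r_T\coloneqq\{x\mid T(x)=T\}$. The form is linear in the first variable. The factor $\frac12$ of \cite{Liu26a} is absorbed into the form.
\item For $\tau$ in the upper half space $\dH_r$, with imaginary parts $y_v$, we put $\tq^T(\tau)\coloneqq\prod_v\te^{2\pi\ti\tr T\tau_v}$ and
\[
u_v\coloneqq(4\pi y_v)^{-1}.
\]
We drop the subscript $v_0$. For $w\in\Herm_r(\dR)$, $\partial_w$ is the derivative in $u$ in the direction $w$, and $\partial^I$ is a partial derivative in $u$ of order $|I|$.
\item If $a(\eps)=a_0+a_1\log\eps+o(1)$ as $\eps\to0^+$, we put $\CT a\coloneqq a_0$.
\end{itemize}

\section{Archimedean local height pairing with coefficients}\label{ss:2}

In this section, $X$ is any compact K\"ahler manifold of dimension $p$. Let $M$ be a complex local system on $X$ with a Hodge structure of weight zero, polarized by a flat hermitian form. The flat differential splits as $\rD=\rd'+\rd''+\theta+\ol\theta$, where $\rd'+\rd''$ preserves the Hodge type of the coefficient and $\theta$ is the Higgs field. As in \cite[\S4]{Liu26a}, put $\rD'\coloneqq\rd'+\ol\theta$, $\rD''\coloneqq\rd''+\theta$ and $\rD^{\mathtt c}\coloneqq(4\pi\ti)^{-1}(\rD'-\rD'')$, so that $\DDc=\frac{\ti}{2\pi}\rD'\rD''$.

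Let $\Lambda$ be the adjoint of the Lefschetz operator, and put $\Delta\coloneqq\frac1{4\pi}(\rD\rD^*+\rD^*\rD)$, with harmonic projection $\bH$ and Green operator $\bG$. By Deligne's K\"ahler identities \cite[\S2]{Zuc79}, $\Delta$ commutes with $\Lambda,\rD',\rD''$, and
\begin{equation}\label{eq:kahler}
\Delta\beta=-\DDc\Lambda\beta\qquad\text{if }\rD'\beta=\rD''\beta=0.
\end{equation}
Put $(\alpha,\beta)_X\coloneqq\int_X\alpha\wedge\ol\beta$, the coefficients being contracted by the flat form. In even degrees, the operators $\Lambda$, $\DDc$ and $\Delta$ are symmetric for this pairing. Define
\[
B(\alpha,\beta)\coloneqq(\Lambda\bG\alpha,\beta)_X.
\]
This form is bounded on $L^2\times L^2$. For $\beta$ as in \eqref{eq:kahler}, we have
\begin{equation}\label{eq:B}
B(\DDc\alpha,\beta)=-(\alpha,\beta-\bH\beta)_X,\qquad B(\beta,\DDc\alpha)=-(\beta-\bH\beta,\alpha)_X.
\end{equation}

A \emph{cycle of codimension $r$ with coefficients in $M$} is a finite sum of immersed compact complex submanifolds of codimension $r$, each equipped with a flat section of $M$ of type $(0,0)$. We identify a cycle $Z$ with its current of integration, which is killed by $\rD'$ and $\rD''$. It is cohomologically trivial if and only if $\bH Z=0$.

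\begin{definition}\label{de:height}
For cycles $Z_1,Z_2$ whose codimensions add up to $p+1$, put
\[
\langle Z_1,Z_2\rangle_X\coloneqq\tfrac12\CT B\bigl(\te^{-\eps\Delta}Z_1,\te^{-\eps\Delta}Z_2\bigr),
\]
provided that the constant term exists.
\end{definition}

The next lemma shows that this extends the usual canonical pairing, which for curves is the one in \cite{Bry89} and \cite[\S5]{Liu26a}.

\begin{lem}
The current $g_1\coloneqq\Lambda\bG Z_1$ is smooth away from $Z_1$ and satisfies $\DDc g_1+Z_1=\bH Z_1$. If the supports are disjoint, then $\langle Z_1,Z_2\rangle_X=\frac12(g_1,Z_2)_X$. If in addition $\bH Z_2=0$, then $g_1$ may be replaced by any current with the same two properties.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:kahler} and elliptic regularity. We have $B(\te^{-\eps\Delta}Z_1,\te^{-\eps\Delta}Z_2)=(\te^{-2\eps\Delta}g_1,Z_2)_X$, and $\te^{-2\eps\Delta}g_1\to g_1$ uniformly near $Z_2$. Finally, if $\DDc g=0$ and $g$ is smooth near $Z_2$, then $(g,Z_2)_X=-\lim_\eps(\te^{-\eps\Delta}g,\DDc\Lambda\bG Z_2)_X=0$.
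\end{proof}

\begin{remark}
Suppose that $p=1$ and $Z_i=\sum_P\sigma_{i,P}[P]$. Let $z$ be a coordinate at $P$ such that the K\"ahler form is $\frac{\ti}{2\pi}\rd z\wedge\rd\ol z$ at $P$. The leading term of $\Lambda\te^{-t\Delta}Z_1$ near $P$ is $t^{-1}\te^{-|z|^2/t}\sigma_{1,P}$. Integrating in $t$ gives
\[
2\langle Z_1,Z_2\rangle_X=\sum_P\lim_{z\to0}\Bigl((g_1(z),\sigma_{2,P})+(\sigma_{1,P},\sigma_{2,P})\log\tfrac{\te^\gamma|z|^2}{2}\Bigr),
\]
with $\gamma$ Euler's constant. Thus Definition \ref{de:height} generalizes the regularization by tangent vectors of \cite{GZ86}.
\end{remark}

\section{Funke--Millson theory for orthogonal and unitary groups}\label{ss:3}

In this section, $r\in\{r_1,r_2\}$; when $\lambda=0$ we allow any $r\leq n$.

For a real place $v$, let $M_v$ be the space of traceless tensors in $\tS_{\mu_v}(V_v\otimes_\dK\dC)\otimes\tS_{\mu'_v}(\ol{V_v\otimes_\dK\dC})$, where $\tS$ denotes the Schur functor. It carries the hermitian form induced from $V_v$. Let $\rho_v$ be the representation of $\GL_r(\dK)$ on $U_{r,v}\coloneqq\tS_{\mu_v}(\dC^r)\otimes\tS_{\mu'_v}(\ol{\dC^r})$. For $x\in V_v^r$, let
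\[
\sigma_v(x)\in U_{r,v}\otimes M_v
\]
be the projection of $x^{\otimes|\mu_v|}\otimes\ol x^{\otimes|\mu'_v|}$. The polynomial $\sigma_v$ is $H(F_v)$-equivariant, and $\sigma_v(bx)=\rho_v(b)\sigma_v(x)$. Put $M\coloneqq\bigotimes_vM_v$ and $U_r\coloneqq\bigotimes_vU_{r,v}$. For $x_i\in V_v^{r_i}$, contraction gives
\[
(\sigma_v(x_1),\sigma_v(x_2))=P_v(T(x_1,x_2))\in U_{r_1,v}\otimes\ol{U_{r_2,v}}
\]
for a polynomial $P_v$ on $\Herm_n$ that does not depend on the signature of $V_v$. Put $P_\lambda\coloneqq\bigotimes_vP_v$.

Write $V_{v_0}=\dK^p\oplus\dC$, with the form $\sum_\alpha|x_\alpha|^2-|\zeta|^2$. The last summand is the base point of the domain $\fD$ of oriented negative planes (if $d=1$) or negative lines (if $d=2$). The tangent vector $z\in\dC^p$ is the endomorphism
\[
Y_z\colon((x_\alpha),\zeta)\mapsto\Bigl((z_\alpha\zeta),\sum_\alpha\ol z_\alpha x_\alpha\Bigr),
\]
where $z_\alpha\zeta$ is replaced by its real part if $d=1$. Put $\xi_\alpha(Y_z)\coloneqq z_\alpha$ and $\Xi\coloneqq\sum_\alpha\xi_\alpha\wedge\ol\xi_\alpha$. We equip
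\[
X=H(F)\backslash\bigl(\fD\times H(\bA_F^\infty)/L\bigr)
\]
with the K\"ahler form $\frac{\ti}{2\pi}\Xi$. The Chern form of the tautological line bundle is $\Omega\coloneqq\frac d2\cdot\frac{\ti}{2\pi}\Xi$, and $\deg X=\int_X\Omega^p$. The weights of the circle rotating $\zeta$ define a polarized Hodge structure of weight zero on the local system $M$.

For $x\in V^r$ with $T(x)$ totally positive definite, let $\fD_x\subset\fD$ be the locus perpendicular to $x$. The flat section $\bigotimes_v\sigma_v(x)$ has type $(0,0)$ along $\fD_x$.

\begin{definition}
For $T\in\Herm_r(F)$ totally positive definite and $\phi\in\sS((V^\infty)^r)^L$, the \emph{special cycle} $Z_T(\phi)$ is the $U_r$-valued cycle on $X$ whose pullback to $\fD\times\{h\}$ is
\[
\sum_{x\in V^r_T}\phi(h^{-1}x)\,[\fD_x]\otimes\bigotimes_v\sigma_v(x).
\]
\end{definition}

We work at $v_0$, with coordinates $(x_{i\alpha},\zeta_i)$ on $V^r_{v_0}$. Put $\partial_{i\alpha}\coloneqq\frac d2\,\partial/\partial x_{i\alpha}$, with conjugate $\ol\partial_{i\alpha}$. For $w\in\Herm_r(\dR)$, we have the $H(F_{v_0})$-invariant operators
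\[
\rR_w\coloneqq\tr(wT(x)),\qquad
\rL_w\coloneqq\rL_w^+-\sum_{i,j}w_{ij}\partial_{\zeta_i}\partial_{\ol\zeta_j},\qquad\text{where }
\rL_w^+\coloneqq\sum_{i,j,\alpha}w_{ij}\partial_{i\alpha}\ol\partial_{j\alpha}.
\]
The bracket $[\rL_u,\rR_w]$ is the sum of $k\tr(uw)$ and the derivative along $x\mapsto uwx$, and $[\rL_u,[\rL_u,\rR_w]]=2\rL_{uwu}$. The operator $\rL_w$ inserts the invariant tensor, which the traceless projection kills. Hence $\rL_w\sigma=0$.

Let $\delta$ be the Dirac distribution in $\zeta\in\dC^r$. Let $\sF$ be the span of the distributions $Q\cdot\partial\delta$, where $Q$ is a polynomial in the $x_{i\alpha},\ol x_{i\alpha}$ and $\partial$ is a monomial in the $\partial_{\zeta_i},\partial_{\ol\zeta_i}$. For $u>0$ put
\[
\cG_u(Q\cdot\partial\delta)\coloneqq(\te^{-\rL^+_u}Q)\cdot\partial\gamma_u,\qquad
\gamma_u(\zeta)\coloneqq\pi^{-r}(\det u)^{-1}\te^{-\zeta^*u^{-1}\zeta}
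\]
(compare the theta kernels of \cite{Bor98}). This realizes $\te^{-\rL_u}$, in the sense that $\cG_uA=(\te^{-\operatorname{ad}\rL_u}A)\cG_u$ for every polynomial differential operator $A$, as one checks on generators. In particular, $\cG_u$ commutes with the Lie algebra of $H(F_{v_0})$, and
\begin{equation}\label{eq:G}
\cG_u\rL_w=-\partial_w\cG_u,\qquad
\cG_u\rR_w=(\rR_w+\partial_{uwu})\cG_u-\cG_u[\rL_u,\rR_w].
\end{equation}
The same holds for a positive definite space, where $\zeta$ is absent and $\sF$ is the polynomial ring.

Put $A_i\coloneqq\sum_\alpha\ol x_{i\alpha}\xi_\alpha$ and $\Pi\coloneqq\prod_i\frac{\ti}{2}A_i\ol A_i$, omitting wedge signs. Let $\Pi_{ij}$ be the product with $\ol A_i$ and $A_j$ deleted, normalized so that formally $\Pi=\frac{\ti}{2}A_j\ol A_i\Pi_{ij}$. Define
\[
\varphi\coloneqq\delta\,\Pi\,\sigma,\qquad\nu_w\coloneqq\pi\,\delta\sum_{i,j}w_{ij}\Pi_{ij}\,\sigma.
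\]
These are invariant under the stabilizer of the base point, so their images under $\cG_u$ extend to equivariant forms on $\fD$. Fix a basis $\{w_a\}$ of $\Herm_r(\dR)$ that is orthonormal for the trace form.

\begin{proposition}\label{pr:forms}
We have
\begin{enumerate}
\item $\rD'\varphi=\rD''\varphi=0$;
\item $\DDc\nu_w=-\rL_w\varphi$;
\item $\Lambda\varphi=\sum_a\rR_{w_a}\nu_{w_a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\nabla_i\coloneqq\sum_\alpha\xi_\alpha\partial_{i\alpha}$ and $\mathsf X\coloneqq\sum_i(\zeta_i\nabla_i+A_i\partial_{\ol\zeta_i})$. The derivative along $Y_z$ is $(\mathsf X+\ol{\mathsf X})(Y_z)$. Hence $\rd'=-\mathsf X$ and $\rd''=-\ol{\mathsf X}$ on equivariant forms, and the flatness of $\sigma(x)$ reads $\theta\sigma=\mathsf X\sigma$, $\ol\theta\sigma=\ol{\mathsf X}\sigma$. Part (1) follows from $\zeta_i\delta=0$, $A_i\Pi=0$ and their conjugates. Part (3) holds because $\Lambda(\frac{\ti}{2}A_j\ol A_i)=\pi T(x)_{ij}$ on $\zeta=0$.

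For (2), denote by $\sigma_0,\sigma_{\bar j},\sigma_{i\bar j}$ the restrictions to $\zeta=0$ of $\sigma$, $\partial_{\ol\zeta_j}\sigma$, $\partial_{\zeta_i}\partial_{\ol\zeta_j}\sigma$. For $\beta_{ij}\coloneqq\delta\,\Pi_{ij}\sigma_0$ we find
\[
\rd''\beta_{ij}=-(\partial_{\zeta_i}\delta)\ol A_i\Pi_{ij}\sigma_0,\qquad
\theta\beta_{ij}=\delta A_j\Pi_{ij}\sigma_{\bar j}.
\]
The first expression contains every $\ol A_l$ and the second every $A_l$, so $\ol\theta\rd''\beta_{ij}=\rd'\theta\beta_{ij}=0$. Differentiating $\ol\theta\sigma=\ol{\mathsf X}\sigma$ gives $\ol\theta\sigma_{\bar j}=\ol\nabla_j\sigma_0+\sum_l\ol A_l\sigma_{l\bar j}$. We also have $\zeta_i\partial_{\zeta_i}\delta=-\delta$, $\nabla_i\ol A_i=\frac d2\Xi$ and $\nabla_iA_l=0$. Therefore
\[
\rD'\rD''\beta_{ij}=(\partial_{\zeta_i}\partial_{\ol\zeta_j}\delta)A_j\ol A_i\Pi_{ij}\sigma_0
-\delta\,\Pi_{ij}\Bigl(\tfrac d2\Xi\,\sigma_0+(\nabla_i\sigma_0)\ol A_i+A_j\ol\nabla_j\sigma_0+A_j\ol A_i\sigma_{i\bar j}\Bigr).
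\]
Multiply by $\frac{\ti}{2}w_{ij}$ and sum. The left side becomes $\DDc\nu_w$. Since $\rL_w\sigma=0$, we have $\sum w_{ij}\sigma_{i\bar j}=\rL_w^+\sigma_0$. The four terms in parentheses then give the Leibniz expansion of $\rL_w^+(\Pi\sigma_0)$; for $d=1$ one uses here that $w$ is symmetric and that $\xi_\alpha\xi_\alpha=0$. So the right side becomes $-\rL_w\varphi$.
\end{proof}

For $x\in V^r$, put $\varphi(x,u)\coloneqq(\cG_u\varphi)(x)\otimes\bigotimes_{v\neq v_0}\sigma_v(x)$, and define $\nu_w(x,u)$ likewise. The former is the form of Kudla--Millson and Funke--Millson \cite{KM90,FM06}. By construction, for $b\in\GL_r(\dK)$ acting at $v_0$,
\begin{equation}\label{eq:equivariance}
\varphi(bx,bub^*)=\rho(b)\varphi(x,u),\qquad\nu_{bwb^*}(bx,bub^*)=\rho(b)\nu_w(x,u).
\end{equation}
For any $T\in\Herm_r(F)$, define smooth forms on $X$ by
\[
\rF_T(u)\coloneqq\sum_{x\in V^r_T}\phi(h^{-1}x)\varphi(x,u),\qquad
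\rN_{T,w}(u)\coloneqq\sum_{x\in V^r_T}\phi(h^{-1}x)\nu_w(x,u).
\]
Proposition \ref{pr:forms} gives
\begin{equation}\label{eq:transgression}
\rD'\rF_T=\rD''\rF_T=0,\qquad\partial_w\rF_T=\DDc\rN_{T,w}.
\end{equation}

\begin{lem}\label{le:estimate}
Let $T$ be totally positive definite and $r\leq p$. As $\eps\to0$, locally uniformly in $u$,
\[
\|(\partial^I\rF_T)(\eps u)\|_{L^1}\ll\eps^{-|I|},\qquad\|(\partial^I\rF_T)(\eps u)\|_{L^\infty}\ll\eps^{-|I|-r},
\]
and the same bounds hold for $\rN_{T,w}$. Moreover, $\rF_T(\eps u)\to Z_T(\phi)$ as currents, and $\bH\rF_T(u)=\bH Z_T(\phi)$.
\end{lem}

\begin{proof}
At any point of $\fD$, let $\zeta$ denote the negative component of $x$. On $V^r_T$ the majorant at $v_0$ is $\tr T+2|\zeta|^2$. Hence the term of $x$ is $O(\eps^{-r-|I|}\te^{-c|\zeta|^2/\eps})$ for some $c>0$. On a compact fundamental set, only finitely many lattice points $x$ reach $|\zeta|\leq1$, and the others contribute $O(\te^{-c'/\eps})$ in total. For each $x$, the tuple $\ol\zeta$ is a holomorphic section of a vector bundle, with zero locus $\fD_x$ and derivative $-(A_i)_i$. It vanishes transversally because $T>0$. This gives the bounds.

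Near $\fD_x$ we have $\cG_{\eps u}\varphi=\gamma_{\eps u}(\zeta)(\Pi\sigma+O(|\zeta|+\eps))$, and $\Pi$ is the Lebesgue form of the normal coordinates $\ol\zeta$ up to $O(|\zeta|)$. This gives the limit. The last assertion follows from \eqref{eq:transgression}.
\end{proof}

\begin{lem}\label{le:degenerate}
Suppose that $\lambda=0$ and $x=(x',0)$, with $m\geq1$ zeros. Let $u''$ be the lower right $m\times m$ block of $u$, and $u'$ its Schur complement. Then
\[
\nu_w(x,u)=\nu_{\partial_wu'}(x',u')\wedge(-\Omega)^m+(\partial_w\log\det u'')\,\varphi(x',u')\wedge(-\Omega)^{m-1}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:equivariance}, both sides are invariant under the matrices $b=\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$, which fix $x$. So we may assume $u=\diag(u',1_m)$. Then $\cG_u$ factors. A term $\Pi_{ij}$ with $i\neq j$ and one index among the last $m$ is odd in the corresponding vector, so it contributes zero. It remains to note that in genus one, $\varphi(0,1)=-\Omega$ and $\nu_1(0,1)=1$.
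\end{proof}

\section{Fourier coefficients of the Eisenstein series}\label{ss:4}

We first pass from $\sF$ to the Weil representation at one real place. Let $K\subset G_r(\dR)$ be the stabilizer of $\ti1_r$, and let $\mathfrak g$ be the derived algebra of the complexified Lie algebra. For $\tau=b+\ti y$, put $g_\tau\coloneqq n(b)m(y^{1/2})$ in the usual notation, so that
\[
\omega(g_\tau)\Phi(x)=(\det y)^{k/2}\te^{2\pi\ti\tr bT(x)}\Phi(y^{1/2}x).
\]
The map $\iota f\coloneqq\te^{-2\pi\tr T(x)}\cG_{1/4\pi}f$ identifies $\sF$ with the space of Hermite functions; this is the Fock model. The algebra $\mathfrak g$ acts on Schwartz functions by the span of the $\rR_w$, the $\rL_w$ and their brackets. Conjugation by $\iota$ is the Cayley automorphism of this span, which does not depend on the signature. We may therefore regard $\rR_w,\rL_w$ as elements of $\mathfrak g$, by requiring $\omega(\rR_w)\iota=\iota\rR_w$ and $\omega(\rL_w)\iota=\iota\rL_w$. They span $\mathfrak p^+$ and $\mathfrak p^-$ respectively, and their brackets span the compact part $\mathfrak k$ of $\mathfrak g$.

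Let $\Psi$ be a smooth $K$-finite function on $G_r(\dR)$ with $\Psi(n(b)g)=\te^{2\pi\ti\tr bT}\Psi(g)$. Put
\[
\Psi^\flat(u)\coloneqq(\mathsf k_y\Psi)(g_\tau)/\tq^T(\tau),\qquad
\mathsf k_y\coloneqq\exp\bigl(-\tfrac12[\rL_1,\rR_{\log y}]\bigr).
\]
On $\sF$ we have $\mathsf k_yf(x)=(\det y)^{-k/2}f(y^{-1/2}x)$. Thus $\Psi(g)=\omega(g)\iota f(x)$ gives $\Psi^\flat(u)=\cG_uf(x)$. We say that a $U_r$-valued $\Psi$ has \emph{weight $(k,\rho)$} if it transforms under $\mathfrak k$ like $\varphi$. In that case $\Psi^\flat=(\det y)^{-k/2}\rho(y^{-1/2})\Psi(g_\tau)/\tq^T$ is the classical Fourier coefficient.

\begin{lem}\label{le:maass}
We have $(\rL_w\Psi)^\flat=-\partial_w\Psi^\flat$ and $(\rR_w\Psi)^\flat=(\tr wT+\partial_{uwu})\Psi^\flat-([\rL_u,\rR_w]\Psi)^\flat$.
\end{lem}

\begin{proof}
The operators $\partial_w$ and $\tr wT+\partial_{uwu}$ are induced by complex vector fields on $\dH_r$ that do not depend on $T$. The derivative of $(\mathsf k_y\Psi)(g_\tau)$ along a vector field is $(\mathsf k_yY\Psi)(g_\tau)$, where $Y\in\mathfrak g$ depends on $\tau$ but not on $\Psi$. Since $\mathfrak g$ acts faithfully on $\sF$, we can read off $Y$ from \eqref{eq:G}.
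\end{proof}

The \emph{Maass Laplacian} is $\Box\coloneqq\sum_a\rR_{w_a}\rL_{w_a}$. In weight $(k,\rho)$, it is a positive multiple of $\ol\partial^*\ol\partial$ on the corresponding hermitian vector bundle over $\dH_r$. For $r=1$ it is the usual weighted hyperbolic Laplacian.

Consider families $(\Psi_w)_w$ that transform under $\mathfrak k$ like $(\rL_w\varphi)_w$; these are the $(0,1)$-forms with values in the bundle. Let $\cD$ be the operator $(\Psi_w^\flat)_w\mapsto\sum_a(\rR_{w_a}\Psi_{w_a})^\flat$, which is a multiple of $\ol\partial^*$. By \eqref{eq:equivariance}, $(\nu_w)_w$ is such a family. Proposition \ref{pr:forms}(3), \eqref{eq:transgression} and \eqref{eq:kahler} now give
\begin{equation}\label{eq:laplace}
\Box=-\cD\circ(\partial_w)_w,\qquad\cD\rN_T=\Lambda\rF_T,\qquad\Box\rF_T=\Delta\rF_T.
\end{equation}
By Lemma \ref{le:maass}, on $T$-th coefficients we have
\begin{equation}\label{eq:drift}
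\Box=-\partial_T+\cA,
\end{equation}
where $\cA$ is a differential operator in $u$, with polynomial matrix coefficients, that commutes with the dilations $u\mapsto\eps u$.

A section over $\dH_r$ has \emph{moderate growth} if its norm is at most exponential in the distance to the base point. For such a section $a$, we denote by $\te^{-t\Box}a$ the solution of $(\partial_t+\Box)a_t=0$, $a_0=a$, that has moderate growth locally uniformly in $t\geq0$. We apply this to a coefficient through its product with $\tq^T$. The solutions we need will be written down. They are unique: for a compactly supported Lipschitz function $\chi$, integration by parts gives $\frac{\rd}{\rd t}\|\chi a_t\|^2\leq c\|a_t\ol\partial\chi\|^2$. Letting $\chi$ tend to $\te^{-A\cdot\mathrm{dist}}$ with $A$ large, Gronwall's lemma shows that $a_0=0$ forces $a_t=0$.

Now take $r=n$. Let $\dV$ be the totally positive definite ad\`elic space with finite part $V^\infty$; it is incoherent. For a Schwartz function $\Phi$ on $\dV^n$ or $V(\bA_F)^n$, let $\rE(s,g,\Phi)$ be the Eisenstein series of the standard section
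\[
\mathsf f_\Phi(s,g)\coloneqq\omega(g)\Phi(0)\,\bigl|\det a(g)\,\ol{\det a(g)}\bigr|_{\bA_F}^s,
\]
where $m(a(g))$ is the Levi part of $g$ in the Iwasawa decomposition.\footnote{In the orthogonal case our $s$ is half of the one in \cite{Kud97,Liu26a}.} We use two known facts.
\begin{itemize}
\item The series is holomorphic at $s=0$, and it vanishes there for $\Phi$ on $\dV^n$ (see \cite{Kud97,Liu11,GS19}).
\item For $\Phi$ on $V(\bA_F)^n$, the Siegel--Weil formula \cite[Theorem~7.1]{GQT14} reads
\begin{equation}\label{eq:sw}
\rE(0,g,\Phi)=2\int_{H(F)\backslash H(\bA_F)}\sum_{x\in V^n}\omega(g)\Phi(h^{-1}x)\,\rd h,
\end{equation}
where $\rd h$ has total mass one.\footnote{For $d=1$ the formula is stated for $\mathrm O(V)$. As $n<\dim V$, every $x\in V^n$ is fixed by a rational reflection, so the averages over $\mathrm O(V)$ and $\mathrm{SO}(V)$ agree orbit by orbit.}
\end{itemize}

Put $\Phi^\infty\coloneqq\phi_1\otimes\ol{\phi_2}$ and, as in \cite{Liu26a}, $\Phi_\lambda(x)\coloneqq\bigotimes_vP_v(T(x_v))\te^{-2\pi\tr T(x_v)}$ on $\dV^n_\infty$. We call a matrix \emph{split} if it is block diagonal for $n=r_1+r_2$. The polynomial $P_v(T(x))$ is killed by $\rL_w$ for split $w$, so $\Phi_\lambda=\bigotimes_v\iota P_v$. Define
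\[
\rE'_\lambda(g)\coloneqq\frac{\rd}{\rd s}\Big|_{s=0}\rE(s,g,\Phi_\lambda\otimes\Phi^\infty),\qquad C\coloneqq\frac{(-1)^n}{2}\deg X.
\]
Apply $\flat$ at all real places to the $T$-th Fourier coefficient of $\rE'_\lambda$, and denote the result, for split $(u_v)_v$, by $\cE_T$. For $\lambda=0$ we allow all $(u_v)_v$ and write $c_T$. A polynomial $Q$ on $\Herm_n$ defines the element $Q(\rR)\in\operatorname{Sym}\mathfrak p^+$ that acts on $\sF$ as multiplication by $Q(T(x))$.

\begin{lem}\label{le:raising}
We have $\rE'_\lambda=P_\lambda(\rR)\rE'_0$.
\end{lem}

\begin{proof}
Work at one real place. The map $Q\mapsto\mathsf f_{\iota Q}(s)$ is injective, since $\cG_uQ(0)$ is a nonzero multiple of $(\det u)^{-k}\int_{S>0}Q(-S)\te^{-\tr u^{-1}S}\rd S$. The degenerate principal series is multiplicity free under $K$. Hence $Q(\rR)\mathsf f_{\iota1}(s)=\mathsf f_{\iota Q_s}(s)$, with $Q_s$ polynomial in $s$ and $Q_0=Q$. The difference $Q_s-Q$ contributes to the derivative only central values of incoherent series, which vanish.
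\end{proof}

\begin{proposition}\label{pr:lowering}
Let $\rN^0_{T,w}$ be the form of genus $n$ and trivial weight attached to $\Phi^\infty$. For derivatives at $v_0$, we have
\begin{equation}\label{eq:lower0}
C\,\partial_wc_T=\int_X\rN^0_{T,w}(u)
\end{equation}
and, for split $u$ and $w$,
\begin{equation}\label{eq:lower}
C\,\partial_w\cE_T=\int_X\sum_{x\in V^n_T}\Phi^\infty(h^{-1}x)\Bigl(\nu_{w_1}(x_1,u_1)\wedge\ol{\varphi(x_2,u_2)}+\varphi(x_1,u_1)\wedge\ol{\nu_{w_2}(x_2,u_2)}\Bigr).
\end{equation}
The same holds after right translation by $g^\infty\in G_n(\bA_F^\infty)$, with $\omega(g^\infty)\Phi^\infty$ on the right side.
\end{proposition}

\begin{proof}
In genus $n$ and trivial weight, write $\nu_w=\psi_w\Omega^p$ with $\psi_w\in\sF$. We claim that
\[
\rL_w\mathsf f_{\iota1}(s)=(-1)^ps\,\mathsf f_{\iota\psi_w}(s).
\]
Both sides lie in the same induced representation. By \eqref{eq:equivariance}, their differences for varying $w$ span a $\mathfrak k$-stable space, so it suffices to compare the values at the identity, where $u=1/4\pi$. We have $\mathsf f_{\iota1}(s)^\flat=\det(4\pi u)^{-s}$, so the left side has value $s\,\partial_w\log\det u$ by Lemma \ref{le:maass}. Lemma \ref{le:degenerate} gives $\cG_u\psi_w(0)=(-1)^p\partial_w\log\det u$. The claim follows.

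Thus $\rL_w\rE'_0$ is $(-1)^p$ times the central value of the coherent series with component $\iota\psi_w$ at $v_0$. In \eqref{eq:sw}, the measure $\rd h$ pushes forward to $\Omega^p/\deg X$. This proves \eqref{eq:lower0}.

Now let $w$ be split. Since $\mathfrak k$ acts on $\rE'_0$ by a character, the commutation relations give
\[
\rL_wP_{v_0}(\rR)\rE'_0=P_{v_0}(\rR)\rL_w\rE'_0+Q(\rR)\rE'_0,
\]
where the polynomial $Q$ depends only on $P_{v_0}$, $w$ and that character. The vector $1$ in the positive definite Fock space has the same character and is killed by $\rL_w$. Hence $Q(T(x))=\rL_wP_{v_0}(T(x))=0$, that is, $Q=0$. The central value is equivariant in $\Phi$, so $P_\lambda(\rR)$ multiplies $\psi_w$ by $P_\lambda(T(x))$. Finally,
\[
P_{v_0}(T(x))\,\psi_w\Omega^p=\nu_{w_1}\wedge\ol\varphi+\varphi\wedge\ol{\nu_{w_2}},
\]
and $\cG_u$ is real and factors for split $u$. With Lemma \ref{le:raising}, this proves \eqref{eq:lower}. The argument compares functions on $G_n(\bA_F)$, whence the last assertion.
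\end{proof}

\begin{proposition}\label{pr:split}
Let $T_1,T_2$ be totally positive definite, and put $\bT\coloneqq\diag(T_1,T_2)$. For $T\in\fT(T_1,T_2)$, there is a unique decomposition
\[
\cE_T=\kappa_TP_\lambda(T)+\sum_{v\mid\infty}\cW_{T,v}(u_v)\qquad\text{with }\CT\cW_{T,v}(\eps\bT)=0,
\]
where $\kappa_T$ is the constant obtained for $\lambda=0$. Only finitely many $\kappa_T$ are nonzero. The sum $\cW\coloneqq\sum_T\cW_{T,v_0}$ converges absolutely with all derivatives, and
\begin{equation}\label{eq:symbol}
\CT\cW(\eps\bT)=0,\qquad(\partial^I\cW)(\eps\bT)=O(\eps^{-|I|}|\log\eps|).
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness is clear. The right side of \eqref{eq:lower0} does not involve $u_v$ for $v\neq v_0$, and the analogous formula holds at every $v$, with $V^{(v)}$ in place of $V$. Hence $c_T=\kappa_T+\sum_vc_{T,v}(u_v)$, where the additive constants remain to be chosen.

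Suppose first that $T$ is not positive semidefinite at some place, say $v_0$. Then no other $V^{(v)}$ represents $T$, so $c_T$ depends only on $u$. We take $c_{T,v_0}=c_T$ and the other terms zero. For $x\in V^n_T$, the negative component $\zeta$ vanishes nowhere on $\fD$. The diagonal of $T$ is fixed, so as in Lemma \ref{le:estimate}, $|\zeta|$ is bounded below on a compact fundamental set, uniformly in such $T$ and in the lattice point $x$. By \eqref{eq:lower0}, for every $A$ and $|I|\geq1$,
\begin{equation}\label{eq:decay}
\sum_T\|T\|^A\,|(\partial^Ic_T)(\eps u)|\ll\te^{-c/\eps}
\end{equation}
locally uniformly in $u$, the sum being over such $T$. So $\lim_{\eps\to0}c_T(\eps u)$ exists and is independent of $u$. Choose $y>0$ with $\tr Ty<0$. Along its ray $\tq^T$ grows exponentially, while $\rE'_0$ has moderate growth. The limit is therefore zero, and \eqref{eq:decay} holds for $I=0$ too.

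Next suppose that $T$ is totally positive semidefinite. Only finitely many such $T$ have $c_T\neq0$. If $T$ is nonsingular, no $V^{(v)}$ represents it, so $c_T$ is a constant, which we take as $\kappa_T$. If $T$ has corank $m\geq1$, a change of variables in $\GL_n(E)$ turns it into $\diag(T',0)$. As $V$ is anisotropic, every $x\in V^n_T$ becomes $(x',0)$. Lemma \ref{le:degenerate} gives
\[
C\,\partial_wc_T=\int_X\rN^0_{T',\partial_wu'}(u')\wedge(-\Omega)^m+d_T\,\partial_w\log\det u'',\qquad
d_T\coloneqq\int_X\rF^0_{T'}(u')\wedge(-\Omega)^{m-1}.
\]
Here $d_T$ is constant by \eqref{eq:transgression}. By Lemma \ref{le:estimate}, $(\partial^Ic_T)(\eps u)=O(\eps^{-|I|})$ for $|I|\geq1$, and we can normalize $c_{T,v_0}$ so that
\[
C\,c_{T,v_0}(\eps\bT)=m\,d_T\log\eps+O(\eps).
\]
Doing this at every real place determines $\kappa_T$.

For general $\lambda$, Lemmas \ref{le:maass} and \ref{le:raising} give $\cE_T=(\bigotimes_v\cP_v)c_T$ for differential operators $\cP_v$ in $u_v$, with coefficients polynomial in $u_v$ and $T$. By induction on the degree of the polynomial, Lemma \ref{le:maass} shows that $\cP_v-P_v(T)$ is a sum of terms $a(T)u^J\partial^I$ with $|J|>|I|$. Testing on the positive definite Fock space gives $\cP_v1=\cG_uP_v=P_v(T)$ for split $u$. So we may put
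\[
\cW_{T,v}\coloneqq\cP_vc_{T,v}\otimes\bigotimes_{v'\neq v}P_{v'}(T).
\]
The terms with $|J|>|I|$ contribute $O(\eps\log\eps)$ at $\eps\bT$. All assertions now follow from the estimates for $c_{T,v}$.
\end{proof}

\section{Archimedean arithmetic Siegel--Weil formula for canonical heights}\label{ss:5}

Fix totally positive definite $T_1,T_2$. Write $Z_i,\rF_i,\rN_{i,w}$ for the cycle and the forms attached to $(T_i,\phi_i)$. For $u=\diag(u_1,u_2)$, put
\[
\eta(u)\coloneqq\int_0^1\Bigl((\rN_{1,u_1}(su_1),\bH Z_2)_X+(\bH Z_1,\rN_{2,u_2}(su_2))_X\Bigr)\rd s.
\]
By Lemma \ref{le:estimate}, $(\partial^I\eta)(\eps u)=O(\eps^{1-|I|})$. If both cycles are cohomologically trivial, then $\eta=0$.

\begin{theorem}\label{th:heat}
For all $\lambda,\phi_1,\phi_2$, the pairing $\langle Z_1,Z_2\rangle_X$ exists, and for every $t\geq0$,
\[
C\,\te^{-t\Box}\cW=2\langle Z_1,Z_2\rangle_X+t\,(\Lambda\bH Z_1,\bH Z_2)_X+\eta-B(\te^{-t\Delta}\rF_1,\rF_2),
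\]
where $\Box$ acts in the variable $u_1$. The last term decays exponentially as $t\to\infty$.
\end{theorem}

This contains the first formula of Theorem \ref{th:main}. For arbitrary cycles it still determines the height from $\cW$: one discards the term linear in $t$, lets $t\to\infty$, and then lets $u\to0$ along a ray.

The main point is to compare the two smoothings of a special cycle. Fix $i$ and drop it from the notation. Put $\rF^I(t)\coloneqq(\partial^I\rF)(tT)$. An \emph{expression of order $j\geq0$} is a finite sum of terms $a\,t^{j+|I|}\rF^I(t)$ with $a\in\operatorname{End}U_r$. By Lemma \ref{le:estimate}, it is $O(t^j)$ in $L^1$ and $O(t^{j-r})$ in $L^2$.

\begin{lem}\label{le:parametrix}
There are expressions $S_j$ of order $j$ such that, for every $J\geq r$,
\[
\te^{-t\Delta}Z=\rF(tT)+S_1(t)+\dots+S_J(t)+O(t^{J+1-r})
\]
in $L^2$ as $t\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:laplace} and \eqref{eq:drift},
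\[
(\partial_t+\Delta)\rF^I(t)=(\partial^I\cA\rF)(tT)=\sum_{|I'|\geq|I|}a_{I,I'}\,t^{|I'|-|I|}\rF^{I'}(t)
\]
with constant matrices $a_{I,I'}$. So $(\partial_t+\Delta)\rF(tT)$ has order $0$. Moreover, $\partial_t+\Delta$ sends $t^{j+1+|I|}\rF^I$ to $(j+1+|I|)t^{j+|I|}\rF^I$ plus an expression of order $j+1$. Hence an error of order $j$ can be removed by adding an expression of order $j+1$, at the cost of an error of order $j+1$. By induction we obtain $S\coloneqq\rF(tT)+S_1+\dots+S_J$ such that $R\coloneqq(\partial_t+\Delta)S$ has order $J$.

By Lemma \ref{le:estimate}, $S(t)$ is bounded in $L^1$ and tends to $Z$ as a current when $t\to0$. Duhamel's formula gives
\[
S(t)-\te^{-t\Delta}Z=\int_0^t\te^{-(t-s)\Delta}R(s)\,\rd s.
\]
The heat semigroup contracts $L^2$, and $\|R(s)\|_{L^2}\ll s^{J-r}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:heat}]
Put $\beta(u)\coloneqq B(\rF_1(u_1),\rF_2(u_2))$. Summing \eqref{eq:lower} over $\fT(T_1,T_2)$ gives
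\[
C\,\partial_w\cW=(\rN_{1,w_1},\rF_2)_X+(\rF_1,\rN_{2,w_2})_X.
\]
By \eqref{eq:transgression} and \eqref{eq:B}, we deduce
\begin{equation}\label{eq:closed}
\partial_w(C\cW+\beta)=(\rN_{1,w_1},\bH\rF_2)_X+(\bH\rF_1,\rN_{2,w_2})_X.
\end{equation}
By Lemma \ref{le:estimate}, $\bH\rF_i=\bH Z_i$, and the right side stays bounded at $\eps u$ as $\eps\to0$, locally uniformly in $u$. So $(C\cW+\beta)(\eps u)$ has a limit $h_0$ independent of $u$. Integration along the ray gives
\[
C\cW+\beta=h_0+\eta.
\]
Together with \eqref{eq:symbol}, this shows that $\CT\beta(\eps\bT)=h_0$ and $(\partial^I\beta)(\eps\bT)=O(\eps^{-|I|}|\log\eps|)$.

Insert Lemma \ref{le:parametrix}, with $J=n$, into both arguments of $B$. The remainder for $Z_1$ is $O(\eps^{n+1-r_1})$ in $L^2$ and is paired with a form that is $O(\eps^{-r_2})$, so it contributes $O(\eps)$. The same holds for $Z_2$. The leading terms give $\beta(\eps\bT)$. Every other term is a constant matrix applied to $\eps^{j+|I|}(\partial^I\beta)(\eps\bT)$ with $j\geq1$. Hence
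\[
B(\te^{-\eps\Delta}Z_1,\te^{-\eps\Delta}Z_2)=\beta(\eps\bT)+O(\eps\log\eps).
\]
So the height exists, and $h_0=2\langle Z_1,Z_2\rangle_X$. This proves the formula for $t=0$.

By \eqref{eq:closed} and \eqref{eq:laplace}, $\Box\eta=-(\Lambda\rF_1,\bH Z_2)_X=-(\Lambda\bH Z_1,\bH Z_2)_X$. Since also $\Box\rF_1=\Delta\rF_1$, the right side of the asserted formula is killed by $\partial_t+\Box$. It has moderate growth, locally uniformly in $t$, because $\tq^{T_1}$ and the Fourier coefficients of $\rE'_\lambda$ and of theta series do. So it equals $C\te^{-t\Box}\cW$. Finally, $B$ ignores harmonic parts, and the nonzero spectrum of $\Delta$ is bounded away from zero. This gives the decay.
\end{proof}

For large weights, the holomorphic projection can be taken term by term. Put $\varrho\coloneqq\frac d2(r_1-1)+1$. For a function $a$ of $y=(4\pi u_1)^{-1}$, Sturm's integral \cite{Stu81} is
\begin{equation}\label{eq:sturm}
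\St(a)\coloneqq\Bigl(\int_{y>0}\rho(y)\,\rd\mathsf m\Bigr)^{-1}\int_{y>0}\rho(y)a(y)\,\rd\mathsf m,\qquad
\rd\mathsf m\coloneqq(\det y)^{k-2\varrho}\te^{-4\pi\tr T_1y}\rd y.
\end{equation}

\begin{theorem}\label{th:sturm}
Suppose that $\ell_{v_0}>d(r_1-1)$ and that $Z_1,Z_2$ are cohomologically trivial. Then for every $u_2$,
\[
2\langle Z_1,Z_2\rangle_X=C\sum_{T\in\fT(T_1,T_2)}\St(\cW_{T,v_0}),
\]
where the sum and the integrals converge absolutely.
\end{theorem}

\section{Proof of Theorem \ref{th:sturm}}\label{ss:6}

Write $r=r_1$ and $\ell=\ell_{v_0}$, so that $\ell/2>\varrho-1$. The letter $A$ denotes a large constant that may vary. For $y>0$ put
\[
\vartheta(y)\coloneqq\int_X\sum_{x\in V^r_{T_1}}|\phi_1(h^{-1}x)|\,\te^{-\zeta^*y\zeta}\,\Omega^p.
\]

\begin{lem}\label{le:converge}
For every $A$, we have $\int_{y>0}\|\rho(y^{1/2})\|(1+\tr y)^A(1+\vartheta(y))\,\rd\mathsf m<\infty$.
\end{lem}

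\begin{proof}
We have $\|\rho(y^{1/2})\|\ll(\det y)^{\ell/2}(1+\tr y)^A$. So it suffices to integrate $1+\vartheta$ against $(\det y)^{k-2\varrho+\ell/2}\te^{-\tr T_1y}\rd y$. The exponent exceeds $-1$, which settles the term $1$.

Put $S(\zeta)\coloneqq T_1+\zeta\zeta^*$, taking the real part if $d=1$. The integral of $\te^{-\zeta^*y\zeta}$ in $y$ is a multiple of $\det S(\zeta)^{\varrho-k-\ell/2}$. The integral over $X$ unfolds to a finite multiple of the invariant integral over $\{x\in V^r_{v_0}\mid T(x)=T_1\}$. The positive component of such an $x$ has moment matrix $S(\zeta)$. By the Wishart formula, the invariant measure therefore pushes forward to a multiple of $\det S(\zeta)^{k-1-\varrho}\rd\zeta$ on $\dC^r$. We are left with
\[
\int_{\dC^r}\det S(\zeta)^{-1-\ell/2}\rd\zeta=c\int_{y>0}(\det y)^{\ell/2-\varrho}\te^{-\tr T_1y}\rd y,
\]
which is finite because $\ell/2>\varrho-1$.
\end{proof}

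On $V^r_{T_1}$, the majorant of $y^{1/2}x$ is $\tr T_1y+2\zeta^*y\zeta$. Hence \eqref{eq:equivariance} with $b=y^{1/2}$ gives
\begin{equation}\label{eq:bounds}
\begin{aligned}
|\rho(y^{1/2})\varphi(x,u_1)|&\ll(1+\tr y)^A\te^{-\zeta^*y\zeta},\\
|\rho(y^{1/2})\nu_w(x,u_1)|&\ll\|y^{1/2}wy^{1/2}\|\,(1+\tr y)^A\te^{-\zeta^*y\zeta}.
\end{aligned}
\end{equation}
By \eqref{eq:laplace}, $B(\rF_1,\rF_2)=\cD a$ with $a_w\coloneqq(\rN_{1,w},\bG\rF_2)_X$. The components of $\int\rho(y)\cD a\,\rd\mathsf m$ are, up to a constant, the Petersson products of $\ol\partial^*a$ with the holomorphic sections $e\,\tq^{T_1}$, $e\in U_r$. They are taken over the quotient of $\dH_r$ by a lattice of translations, which is a complete manifold. By \eqref{eq:bounds} and Lemma \ref{le:converge}, the norms of $a$ and $\ol\partial^*a$ are integrable against the norm of $e\,\tq^{T_1}$. Using cutoff functions with bounded gradient, we may integrate by parts, and we get $\St B(\rF_1,\rF_2)=0$. Theorem \ref{th:heat} at $t=0$ now gives
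\[
2\langle Z_1,Z_2\rangle_X=C\St(\cW).
\]

It remains to exchange the sum and the integral. Regard $\cW_T\coloneqq\cW_{T,v_0}$ as a function of $y$. Put $y_s\coloneqq y+s1_r$ for $0\leq s\leq1$, and let $y_{\min}$ be the least eigenvalue of $y$. In \eqref{eq:lower}, the sum of the absolute values over $x_2$ is bounded on $X$, since $u_2$ is fixed. So \eqref{eq:bounds} gives
\[
\sum_T\Bigl|\rho(y_s^{1/2})\frac{\rd}{\rd s}\cW_T(y_s)\Bigr|\ll\frac{(1+\tr y)^A\vartheta(y)}{y_{\min}+s}.
\]
We also have $\|\rho(y^{1/2}y_s^{-1/2})\|\leq(y_{\min}/(y_{\min}+s))^{\ell/2}$. As $\ell>0$, integration in $s$ yields
\[
\sum_T\bigl|\rho(y^{1/2})\bigl(\cW_T(y)-\cW_T(y+1_r)\bigr)\bigr|\ll(1+\tr y)^A\vartheta(y).
\]
On the segment from $1_r$ to $y+1_r$, the function $\vartheta$ is bounded, so \eqref{eq:lower} and \eqref{eq:bounds} give $\sum_T|\cW_T(y+1_r)|\ll(1+\tr y)^A$. Lemma \ref{le:converge} and Fubini's theorem finish the proof. \qed

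\section{Proof of Theorem \ref{th:modular}}\label{ss:7}

Put $r=r_1=r_2$, and fix a place $v_1$ with $\ell_{v_1}>0$. We begin with a criterion for cuspidality. Let $T_1\in\Herm_r(F)$ be singular, and choose $0\neq e\in E^r$ with $T_1e=0$. For $t\geq1$, let $b_t\in\GL_r(E_{v_1})$ multiply $e$ by $t$ and fix its orthogonal complement. The $T_1$-th Fourier coefficient $\Psi_{T_1}$ of a \emph{holomorphic} automorphic form of weight $(k,\rho_{v_1})$ at $v_1$ satisfies
\[
|\Psi_{T_1}(m(b_t)g^\infty)|=t^k|\rho_{v_1}(b_t)\Psi_{T_1}(g^\infty)|\geq t^{k+\ell_{v_1}}|\Psi_{T_1}(g^\infty)|.
\]
So the form is cuspidal as soon as, for all singular $T_1$ and all $g$,
\begin{equation}\label{eq:exponent}
\Psi_{T_1}(m(b_t)g)=t^k(a_0+a_1\log t)\quad\text{with $a_0,a_1$ independent of $t$.}
\end{equation}

Every theta series of $V^{(v)}$ satisfies \eqref{eq:exponent}. Indeed, if $T(x)=T_1$, then the vector $e^*x$ is isotropic, hence zero, so $b_tx=x$.

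The restriction of $\rE'_\lambda$ also satisfies \eqref{eq:exponent}, in either variable. To see this, take $T\in\fT(T_1,T_2)$ and regard $e$ as a vector of $E^n$. If $Te\neq0$, then $T$ is indefinite and is represented by no $V^{(v)}$. Then $c_T$ is constant by \eqref{eq:lower0}, and is zero by moderate growth. If $Te=0$, then \eqref{eq:lower0} at $v_1$ and \eqref{eq:equivariance} show that $t\frac{\rd}{\rd t}c_T(b_t^{-1}u_{v_1}b_t^{-1})$ is independent of $t$. The same holds for the translates by $G_n(\bA_F^\infty)$. So the $T$-th coefficient of $\rE'_0$ satisfies \eqref{eq:exponent} for all $g\in G_n(\bA_F)$. This property is preserved by the right derivative $P_\lambda(\rR)$ and by summation over $T$.

Let $\Theta_{i,v}$ be the theta series on $G_r(\bA_F)$, with values in forms on $X^{(v)}$, whose classical expansion is $\sum_T\rF_T\tq^T$ for the Schwartz function $\phi_i$. By Proposition \ref{pr:forms}(3), $\Lambda\Theta_{i,v}$ is a sum of raising operators applied to theta series. It is therefore orthogonal to every holomorphic cusp form. Since $2r>p$, the operator $\Lambda$ is injective on forms of degree $2r$. Hence
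\begin{equation}\label{eq:orthogonal}
\Theta_{i,v}\text{ is orthogonal to every holomorphic cusp form.}
\end{equation}
The harmonic part $\bH\Theta_{i,v}$ is holomorphic by \eqref{eq:transgression}, and cuspidal by the criterion. So it vanishes. By Lemma \ref{le:estimate}, all the cycles are cohomologically trivial.

Put $C_v\coloneqq\frac12\deg X^{(v)}$ and
\[
\mathcal B_v\coloneqq\sum_{T_1,T_2}B(\rF_{T_1},\rF_{T_2})\,\tq^{T_1}(\tau_1)\tq^{T_2}(\tau_2),\qquad
\mathcal H\coloneqq\rE'_\lambda|_{G_r\times G_r}+\sum_vC_v^{-1}\mathcal B_v,
\]
where $\mathcal B_v$ is formed on $X^{(v)}$. It is a continuous bilinear pairing of the theta series of $(\varphi,\phi_1)$ and $(\ol\varphi,\ol{\phi_2})$. So it is automorphic of moderate growth, and it is orthogonal to holomorphic cusp forms by \eqref{eq:orthogonal}.

The computation leading to \eqref{eq:closed} applies to $\sum_T\cE_T$ for all $T_1,T_2$, at every real place, and after any finite translation. Its right side is now zero. Thus $\mathcal H$ is holomorphic, and it is cuspidal by the criterion. Its coefficients at totally positive definite $(T_1,T_2)$ are given by Proposition \ref{pr:split} and by Theorem \ref{th:heat} at $t=0$, applied at each $v$. They are the coefficients in Theorem \ref{th:modular}. \qed

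\begin{remark}\label{re:liu}
Suppose that $p=1$, that $\lambda\neq0$, and that $\Phi^\infty$ is regularly supported. Then only nonsingular $T$ contribute to $\cW$. The identity
\[
C\cW=2\langle Z_1,Z_2\rangle_X-B(\rF_1,\rF_2)
\]
extends to all $T_1,T_2\in F$, with height zero unless both are totally positive. Indeed, in the remaining cases $C\cW+B(\rF_1,\rF_2)$ is constant by \eqref{eq:closed}, and both terms tend to zero with $u$. Multiply by $\tq^{T_1}$, sum over $T_1$, and integrate against a holomorphic cusp form over a fundamental domain. By \eqref{eq:orthogonal} the last term disappears. What remains is the averaged identity of \cite[Theorem~1.2]{Liu26a}, with the normalizing constant written as $2/\deg X$.
\end{remark}

\section{Noncompact Shimura curves}\label{ss:8}

In this section, $F=\dQ$, $p=1$, $\lambda\neq0$, and $V$ is isotropic. We read Definition \ref{de:height} with $\Delta$ the self-adjoint Laplacian on square-integrable forms. Then $\Lambda\bG Z$ is the square-integrable Green function of $Z$, as in the higher weight theory of \cite{GZ86,Zha97}.

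\begin{proposition}\label{pr:open}
Both formulae of Theorem \ref{th:main} hold for all $T_1,T_2>0$ and all $\phi_1,\phi_2$.
\end{proposition}

\begin{proof}
Anisotropy entered \S\S\ref{ss:2}--\ref{ss:6} at four points.

The first is the compactness of a fundamental set in the estimates. A vector $x$ of positive norm has negative definite complement, so it pairs nontrivially with every nonzero isotropic vector. On a Siegel set, $|\zeta|$ is therefore bounded below by a constant times a positive power of the height, uniformly for lattice vectors of norm $T_i$. The number of such vectors with $|\zeta|\leq R$ is at most polynomial in $R$ and the height. Hence the theta coefficients that we used decay rapidly at the cusps, with all derivatives, and small cusp neighborhoods contribute $O(\te^{-c/\eps})$ to Lemma \ref{le:estimate} and \eqref{eq:decay}.

The second is that a singular $T(x_1,x_2)$ forces $x_1,x_2$ to be dependent. This still holds, because $x_1^\perp$ is definite.

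The third is Hodge theory, which we need only in degrees $0$ and $2$; these are identified by $\Lambda$. Since $\lambda\neq0$, no nonzero vector of $M$ is killed by all the $Y_z$. For a section $a$ of type $(0,0)$, we thus have
\[
|\rD a|^2=|(\rd'+\rd'')a|^2+|\theta a|^2+|\ol\theta a|^2\geq|(\rd'+\rd'')a|^2+c|a|^2
\]
with $c>0$. So $\Delta$ is bounded below by a positive constant and $\bH=0$. The inverse $\bG$ is bounded on $L^2$, and also on $L^\infty$ by Kato's inequality; the latter bound is what \S\ref{ss:6} needs for $\bG\rF_2$. The integrations by parts are valid because $X$ is complete.

The last is \eqref{eq:sw}. It is replaced by the first term identity of the regularized Siegel--Weil formula \cite[\S3 and \S7]{GQT14}. This says that \eqref{eq:sw} holds with $\Phi$ replaced on the right by $\omega(z)\Phi$, for a certain element $z$ in the center of the enveloping algebra of $H(\dR)$, normalized to act by $1$ on constants. For $T\in\fT(T_1,T_2)$, the $T$-th theta coefficient decays rapidly with all derivatives, so we can move $z$ onto the constant function. Hence \eqref{eq:sw} holds for these Fourier coefficients, and no others were used.
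\end{proof}

\begin{thebibliography}{GQT14}
\bibitem[Bor98]{Bor98} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998).
\bibitem[BY21]{BY21} J.~Bruinier and T.~Yang, \emph{Arithmetic degrees of special cycles and derivatives of Siegel Eisenstein series}, J. Eur. Math. Soc. \textbf{23} (2021).
\bibitem[Bry89]{Bry89} J.-L.~Brylinski, \emph{Heights for local systems on curves}, Duke Math. J. \textbf{59} (1989).
\bibitem[CTY26]{CTY26} L.~Cai, Y.~Tian, and H.~Yin, \emph{Automorphic Green currents}, arXiv:2612.21512.
\bibitem[FM06]{FM06} J.~Funke and J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. \textbf{128} (2006).
\bibitem[GQT14]{GQT14} W.~T.~Gan, Y.~Qiu, and S.~Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. \textbf{198} (2014).
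\bibitem[GS19]{GS19} L.~Garcia and S.~Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. \textbf{215} (2019).
\bibitem[GZ86]{GZ86} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).
\bibitem[Hei01]{Hei01} G.~Hein, \emph{Computing Green currents via the heat kernel}, J. Reine Angew. Math. \textbf{540} (2001).
\bibitem[Ibu99]{Ibu99} T.~Ibukiyama, \emph{On differential operators on automorphic forms and invariant pluri-harmonic polynomials}, Comment. Math. Univ. St. Pauli \textbf{48} (1999).
\bibitem[Kud97]{Kud97} S.~Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. \textbf{146} (1997).
\bibitem[KM90]{KM90} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990).
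\bibitem[LL21]{LL21} C.~Li and Y.~Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups}, Ann. of Math. \textbf{194} (2021).
\bibitem[Liu11]{Liu11} Y.~Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, I}, Algebra Number Theory \textbf{5} (2011).
\bibitem[Liu26a]{Liu26a} Y.~Liu, \emph{Archimedean arithmetic Siegel--Weil formula for general weights over Shimura curves}, arXiv:2605.01646.
\bibitem[Liu26b]{Liu26b} Y.~Liu, \emph{Motivic generating functions and $L$-derivatives of cohomological automorphic representations}, arXiv:2611.10478.
\bibitem[Mau16]{Mau16} K.~Maurischat, \emph{Sturm's operator for scalar weight in arbitrary genus}, arXiv:1609.05000.
\bibitem[Qiu26]{Qiu26} C.~Qiu, \emph{Periods and central $L$-derivatives for unitary groups}, arXiv:2612.41199.
\bibitem[Stu81]{Stu81} J.~Sturm, \emph{The critical values of zeta functions associated to the symplectic group}, Duke Math. J. \textbf{48} (1981).
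\bibitem[Zha97]{Zha97} S.~Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. \textbf{130} (1997).
\bibitem[Zuc79]{Zuc79} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).
\end{thebibliography}

\end{document}
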